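\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\S{\mathbb S}
\def\Sg{\Sigma}
\def\dd{{\rm d}}
\def\ep{\varepsilon}
\def\<{\langle}
\def\>{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The Willmore Problem for Non-orientable Surfaces in 3-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the infimum of the Willmore functional in the regular homotopy
classes of closed surfaces in $\R^3$. At a double point, the tangent planes
of the two sheets can be put in any relative position at arbitrarily small
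cost. It follows that the infimum over Klein bottles, and over every
non-orientable surface of even Euler characteristic, equals $8\pi$ and is
not attained. This disproves the conjecture that Lawson's Klein bottle is
the minimizer. We also show that no class has infimum above $12\pi$, which
is sharp, and we determine exactly which classes have infimum $8\pi$.
The class of Lawson's Klein bottle is shown to contain a smooth minimizer.
\end{abstract}

\section{Introduction}

A central question of M\"obius geometry asks for the best shape of a closed
surface of given topological type, that is, for an immersion minimizing
\[
W(f)=\int|\vec H|^2\,\dd A .
\]
It lies behind the study of Willmore surfaces, of their transforms and of
their classification \cite{Bryant,Ma,MPW}. For orientable surfaces the
general picture is known. A minimizer exists in every genus, and its energy
is below $8\pi$ \cite{Simon,Kusner,BauerKuwert}. In genus one it is the
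Clifford torus, by \cite{MN} in $\R^3$ and by the recent preprint \cite{Tori}
in every codimension.

The non-orientable case looks parallel at first sight. Bryant and Kusner
found minimizing projective planes in $\R^3$, of energy $12\pi$
\cite{Bryant2,Kusner0}. Minimizing Klein bottles exist in $\R^n$ for $n\ge4$
\cite{BHM}; see \cite{NiWang} for recent lower bounds. In $\R^3$ it has been
conjectured, following Kusner \cite{Kusner}, that the best Klein bottle is the
stereographic image of Lawson's minimal surface $\tau_{1,2}\subset\S^3$
\cite{Lawson}, of energy about $9.69\pi$. See \cite{HKS} for numerical
experiments and \cite{BK} for recent work towards this conjecture.

In this paper we show that the conjecture is false, and that the problem has
no solution at all. \emph{For the Klein bottle, and for every closed
non-orientable surface of even Euler characteristic, the infimum of $W$ in
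$\R^3$ is $8\pi$ and is not attained} (Theorem~\ref{thm-even}).

The reason is found by looking at a pair of sheets through one point. A small
catenoid joins two sheets almost for free when they are tangent, as in the
comparison surfaces of \cite{KP,Kusner}. This seems to be a severe
restriction. The catenoid respects orientations only if the sheets
\emph{co-touch}, in the terminology of \cite{Ma}, and two round spheres joined
at points of tangency always give an orientable surface. However, the
functional does not control the tangent plane at a point. That a surface with
square integrable curvature may turn slowly through many scales is well known
\cite{Toro,MS}, and such turning occurs in the analysis of degenerating necks
\cite{LR}. Our observation is that it removes the restriction: a handle, with
either choice of orientation, can be attached at \emph{any} double point.

The same tool applies to the finer problem posed in \cite{Kusner}, that of
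finding the infimum $\beta$ of $W$ in each regular homotopy class. By Pinkall
\cite{Pinkall}, a class is determined by the surface $\Sg$ and an invariant
$\eta\in\Z_8$. Kusner obtained the lower bounds $8\pi$ and $12\pi$ from
multiple points, and upper bounds ranging up to $20\pi$. The situation is now
as follows. The first row is the known one; for the others see
Theorems~\ref{thm-even}, \ref{thm-twelve}, \ref{thm-exist} and~\ref{thm-char}.
\begin{center}
\begin{tabular}{l|l|l}
class & infimum & attained\\ \hline
$\eta=0$, orientable & $\beta<8\pi$ & always\\
$\eta=0$, non-orientable & $\beta=8\pi$ & never\\
$\eta=\pm2$ & $8\pi<\beta\le W(\tau_{1,2})$ & yes for Klein bottles\\
$\eta=4$ & $8\pi<\beta\le12\pi$ & \\
$\eta$ odd & $\beta=12\pi$ &
\end{tabular}
\end{center}
Lawson's Klein bottle has $\eta=\pm2$, so its own class behaves quite
differently from that of our examples. We do not decide whether it is the
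minimizer there, and we do not find the exact values in the third and fourth
rows.

Section~\ref{sec-surface} recalls the facts about multiple points and regular
homotopy that we need. Section~\ref{sec-pair} treats a pair of sheets at a
double point, and Section~\ref{sec-problem} contains the main theorems.
The analysis of weak limits, used only in
Subsections~\ref{subsec-existence} and~\ref{subsec-char}, is left to the
Appendix.

\section{Immersed surfaces in 3-space}\label{sec-surface}

\subsection{Willmore functional and multiple points}

Surfaces are closed and connected, and immersions are smooth, unless stated
otherwise. We put $\vec H=\frac12\Delta f$, so that a round sphere has
$W=4\pi$. The functional is invariant under M\"obius transformations whose
pole is not on the surface. For a surface in $\S^3$ it is computed after
stereographic projection, and it equals the area if the surface is minimal.

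If a point $P$ has exactly $k$ preimages under $f:\Sg\to\R^3$, then
\cite{LY,Kusner,Simon}
\begin{equation}\label{eq-LY}
W(f)=4\pi k+\int_\Sg\Big|\vec H+2\,\frac{(f-P)^\bot}{|f-P|^2}\Big|^2\dd A .
\end{equation}
The last term is the Willmore energy of the surface inverted at $P$.
It vanishes exactly when all mean curvature spheres pass through $P$.
We include a proof of the following known consequence.

\begin{lemma}\label{lem-strict}
An immersion which is not an embedding has $W>8\pi$.
\end{lemma}

\begin{proof}
By \eqref{eq-LY} we only have to exclude $W=8\pi$. In that case let $P$ be a
double point. Inversion at $P$ gives a minimal immersion $X$ of $\Sg$ minus
two points. We claim that $X$ lies in a plane.

If the two sheets at $P$ are tangent, they are graphs of size $O(r^2)$ over
the same plane. The height of $X$ over that plane is then a bounded harmonic
function, hence constant. If they are not tangent, they meet along a curve, so
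$X$ has a double point $Q$. By \eqref{eq-LY} the inversion of $X$ at $Q$ is
minimal too, which gives $(X-Q)^\bot=0$. A smooth cone is flat, and the claim
follows by analyticity.

Thus $f$ is a covering map onto a round sphere. Since $\Sg$ is connected,
$f$ is injective, a contradiction.
\end{proof}

A generic immersion of a surface of odd Euler characteristic has a triple
point \cite{Banchoff}. So \eqref{eq-LY} and approximation give
\begin{equation}\label{eq-odd}
W(f)\ge12\pi\qquad\text{if $\chi(\Sg)$ is odd.}
\end{equation}

\subsection{Regular homotopy classes}

We follow \cite{Pinkall}. An immersion $f$ defines a quadratic form
\[
q:H_1(\Sg;\Z_2)\to\Z_4,\qquad q(a+b)=q(a)+q(b)+2\,a\cdot b .
\]
For a simple closed curve $c$, the value $q(c)$ depends only on the homotopy
class of the injective bundle map $\dd f$ along $c$. It is odd if and only if
$c$ is one-sided. Along a two-sided curve the tangent, conormal and normal form
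a loop in ${\rm SO}(3)$. Then $q(c)=0$ if this loop is not contractible, as for
the boundary of a flat disc, and $q(c)=2$ otherwise.

The \emph{Arf--Brown invariant} $\eta(f)\in\Z_8$ is defined by
\[
\sum_{a\in H_1(\Sg;\Z_2)}i^{\,q(a)}=|H_1(\Sg;\Z_2)|^{1/2}\,e^{\pi i\eta/4}.
\]
Two immersions of $\Sg$ are regularly homotopic, up to a diffeomorphism of
$\Sg$, if and only if they have the same $\eta$. Embedded surfaces are
orientable and have $\eta=0$. M\"obius transformations preserving orientation
preserve $q$, and a reflection changes the sign of $\eta$.

The sphere has $\eta=0$, and the other orientable surfaces have
$\eta\in\{0,4\}$. For the connected sum of $h$ projective planes (genus $h$),
the possible values are the sums of $h$ terms $\pm1$. In particular
$\eta\equiv\chi(\Sg)$ modulo $2$.

\begin{definition}
For a pair $(\Sg,\eta)$ which occurs, put
\[
\beta(\Sg,\eta)=\inf\{W(f): f:\Sg\to\R^3\text{ an immersion with }\eta(f)=\eta\}.
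\]
\end{definition}

\begin{lemma}\label{lem-cut}
Let $c$ be a two-sided simple closed curve with $q(c)=0$. Cut along $c$ and
close the two holes by discs. Then $q$ induces a quadratic form on the new
surface, with the same invariant $\eta$ (summed over the components).
\end{lemma}

\begin{proof}
If $c$ separates, $H_1$ splits orthogonally and the sum defining $\eta$
factors. Otherwise the new homology is $c^\bot/\<c\>$. When $a\cdot c=1$ the
terms of $a$ and $a+c$ cancel, and when $a\cdot c=0$ they are equal. So
cutting divides the sum by $2$ and the order of $H_1$ by $4$.
\end{proof}

\begin{example}\label{exa-lawson}
Lawson's Klein bottle is the minimal surface
\[
\tau_{1,2}(x,y)=(e^{ix}\cos y,\;e^{2ix}\sin y)\in\S^3,
\qquad x,y\in\R/2\pi\Z,
\]
where $(x,y)$ is identified with $(x+\pi,\pi-y)$. Its energy is
\[
W(\tau_{1,2})=\pi\int_0^{2\pi}\sqrt{1+3\sin^2y}\;\dd y\approx9.69\pi .
\]
The integrand is at least $1+\sin^2y$, and its square has mean $5/2$. Hence
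$9\pi<W(\tau_{1,2})<10\pi$.

The curve $c=\{x=0\}$ is two-sided and is mapped to a great circle. Along it
the conormal direction $(i\cos y,2i\sin y)$ makes one full turn against the
constant normal fields, so $q(c)=2$. The class of $c$ is the sum of two disjoint
one-sided curves. Their values of $q$ are odd and add up to $2$, so they are
equal. Therefore $\eta=\pm2$.
\end{example}

\section{Pair of sheets at a double point}\label{sec-pair}

An oriented sheet through a point defines a contact element there. The
relations of \emph{touch} and \emph{co-touch} between two contact elements
\cite[Section~3.2]{Ma} are simple in $\R^3$: the planes coincide, with equal
orientations in the first case and opposite ones in the second. We now show
that every pair of sheets can be made to co-touch.

\subsection{Turning a contact element}

Write $\R^3=\C\times\R$. Fix a smooth function $\varphi$ on the annulus
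$\mathcal A=\{1\le|z|\le2\}$, equal to $0$ near the inner boundary and to $1$
near the outer one. The next lemma is immediate from the continuity of $W$
in $C^2$.

\begin{lemma}\label{lem-glue}
Let $m\ge1$, and let $f_\delta,g_\delta:\mathcal A\to\R^3$ both converge in
$C^2$ to $z\mapsto(z^m,0)$ as $\delta\to0$. Then
$\varphi f_\delta+(1-\varphi)g_\delta$ is an immersion for small $\delta$, and
its energy tends to zero.
\end{lemma}

\begin{lemma}\label{lem-turn}
Let $f$ be an immersion, $D$ an oriented disc around $p\in\Sg$, and $\Pi$ any
oriented plane through $f(p)$. For every $\ep>0$ there is an immersion $f'$
such that
\begin{enumerate}
\item[(i)] $f'=f$ outside $D$, $f'(p)=f(p)$, and $W(f')<W(f)+\ep$;
\item[(ii)] $f'$ maps a neighbourhood of $p$ into $\Pi$, preserving orientation.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f(p)=0$ and write the sheet as a graph $(z,v(z))$ with $v=O(|z|^2)$.
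Apply Lemma~\ref{lem-glue} to $(z,v(\delta z)/\delta)$ and $(z,0)$, and scale
back by $\delta$. This makes the sheet flat near $p$ at arbitrarily small cost.
After scaling we may assume that it contains the unit disc of $\C\times\{0\}$.

Some rotation about a line in this plane carries it to the oriented plane
$\Pi$. Take that line as the first axis and let $R_\vartheta$ be the rotation
about it through the angle $\vartheta$. With $e(x)=(\cos x,\sin x,0)$, replace
the disc by
\begin{equation}\label{eq-spiral}
F(t,x)=e^tR_{\vartheta(t)}\,e(x),\qquad t\le0 .
\end{equation}
Put $a=\vartheta'(t)\sin x$ and $w=\sqrt{1+a^2}$. Writing $R=R_{\vartheta(t)}$,
we have
\[
F_t=e^tR\,(e+ae_3),\qquad F_x=e^tR\,e_x .
\]
So $F$ is an immersion, with metric $e^{2t}(w^2\dd t^2+\dd x^2)$ and unit normal
$n=R(e_3-ae)/w$. Differentiating again,
\[
F_{tt}=e^tR\,\big(e+(2a+a_t)e_3-a\vartheta'e_2\big),\qquad F_{xx}=-e^tR\,e .
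\]
It follows that $\<F_{tt},n\>=e^t(aw+a_t/w)$ and $\<F_{xx},n\>=e^ta/w$, whence
\[
H=e^{-t}\Big(\frac aw+\frac{a_t}{2w^3}\Big),\qquad \dd A=e^{2t}w\,\dd t\,\dd x .
\]
Since $w\ge1$, we obtain
\begin{equation}\label{eq-cost}
W(F)\le\pi\int_{-\infty}^0\big(|\vartheta'|+\tfrac12|\vartheta''|\big)^2\dd t .
\end{equation}

Now take $\vartheta(t)=\vartheta_0(t/T)$, where $\vartheta_0$ is smooth, vanishes
near $0$, and equals the required angle on $(-\infty,-1]$. Then $F$ agrees with
the old disc near its boundary, and is a flat disc in $\Pi$ near the centre.
The right side of \eqref{eq-cost} is $O(1/T)$. It remains to take $T$ large.
\end{proof}

\subsection{Handles at co-touching points}

\begin{proposition}\label{prop-handle}
Let $f$ be an immersion of a closed surface, not necessarily connected.
Suppose $f(p)=f(p')$, and let $D\ni p$ and $D'\ni p'$ be disjoint discs with
arbitrarily chosen orientations. Form a new surface by removing a smaller disc
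from each and attaching a tube across which these orientations extend.
For every $\ep>0$ it has an immersion $f'$, equal to $f$ outside $D\cup D'$,
with
\[
W(f')<W(f)+\ep,\qquad \eta(f')=\eta(f).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem-turn} we may assume that both sheets are flat near the double
point and co-touch there. After a similarity, each contains the disc
$\{|z|\le2\}\times\{0\}$. Consider the catenoid
\[
C(\zeta)=\big(\zeta+1/\bar\zeta,\;2\log|\zeta|\big).
\]
As $\delta\to0$, the two maps
\[
\delta\,C(z/\delta)=\Big(z+\frac{\delta^2}{\bar z},\;2\delta\log\frac{|z|}\delta\Big),
\qquad
\delta\,C(\delta/\bar z)=\Big(z+\frac{\delta^2}{\bar z},\;-2\delta\log\frac{|z|}\delta\Big)
\]
converge to $(z,0)$ in $C^2(\mathcal A)$. Remove $\{|z|<1\}$ from both sheets,
insert the part $\delta\le|\zeta|\le1/\delta$ of $\delta C$, and join it to each
sheet by Lemma~\ref{lem-glue}. The catenoid is minimal, so the added energy
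tends to zero.

The map $z\mapsto z/\delta$ preserves orientation and $z\mapsto\delta/\bar z$
reverses it. As the sheets co-touch, their orientations extend across the tube.
Finally $q=0$ on the waist of the catenoid, and Lemma~\ref{lem-cut} shows that
$\eta$ is unchanged.
\end{proof}

If $\Sg$ is orientable, we may orient both discs by an orientation of $\Sg$,
or reverse one of them. The new surface is orientable in the first case and
non-orientable in the second. Since every immersion with $\eta\ne0$ has a double
point, we get

\begin{corollary}\label{cor-monotone}
Let $\eta\ne0$ occur on $\Sg$, and let $\Sg'$ arise from $\Sg$ by attaching
handles, orientable or not. Then $\beta(\Sg',\eta)\le\beta(\Sg,\eta)$.
\end{corollary}

\section{The Willmore problem in regular homotopy classes}\label{sec-problem}

\subsection{Klein bottles and surfaces of even genus}

\begin{theorem}\label{thm-even}
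Let $\Sg$ be a closed non-orientable surface of even Euler characteristic.
The infimum of $W$ over all immersions of $\Sg$ into $\R^3$ is $8\pi$, and it
is not attained. Moreover $\beta(\Sg,0)=8\pi$.
In particular Lawson's Klein bottle does not minimize $W$ among Klein bottles,
and no other Klein bottle does.
\end{theorem}

\begin{proof}
The surface does not embed in $\R^3$, so every immersion has $W>8\pi$ by
Lemma~\ref{lem-strict}.

Let $\chi(\Sg)=2-2k$, with $k\ge1$. Take two oriented round spheres meeting
along a circle. Together they form an immersed surface with $W=8\pi$ and
$\eta=0$. Choose $k+1$ points on the circle, and apply
Proposition~\ref{prop-handle} at each of them, in disjoint discs.
At the first point use the given orientations of both spheres. At the second
reverse one of them. At the remaining points make any choice.

The resulting surface is connected and has Euler characteristic
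$4-2(k+1)=\chi(\Sg)$. A loop which leaves one sphere through the first tube and
returns through the second reverses orientation. So the surface is
diffeomorphic to $\Sg$. It has $\eta=0$ and $W<8\pi+(k+1)\ep$, with $\ep$
arbitrary. The last assertion follows since $W(\tau_{1,2})>9\pi$.
\end{proof}

\begin{remark}
Each of these surfaces is a smooth immersion assembled from pieces of two
spheres, flat annuli, the annuli \eqref{eq-spiral} and catenoids, with short
interpolations between them. Two round spheres cannot touch at one point and
co-touch at another. This is why the turning is needed.
\end{remark}

\subsection{A sharp bound for all classes}

To reach the classes with $\eta\ne0$ we use three sheets. Let $M$ be a triple
cover of the round sphere whose branch points all have multiplicity three.
It has energy $12\pi$. After a similarity, near a branch point it has the form
\[
f(z)=(z^3,0)+O(|z|^6).
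\]
We insert at this point one of two complete minimal surfaces. The first is
Enneper's surface, an immersed plane. The second is Meeks' immersed M\"obius
strip \cite{Meeks}, with Weierstrass data
\[
g=\zeta^2\,\frac{\zeta+1}{\zeta-1},\qquad
\omega=i\,\frac{(\zeta-1)^2}{\zeta^4}\,\dd\zeta
\]
on $\C^*$, taken modulo $\zeta\mapsto-1/\bar\zeta$. Each has a single end, where
the Weierstrass forms have a pole of order four. So after a similarity each
satisfies $X(\zeta)=(\zeta^3,0)+O(|\zeta|^2)$ at infinity, with the
corresponding bounds for derivatives.

Thus $\delta^{-3}f(\delta z)$ and $\delta^3X(z/\delta)$ both converge to
$(z^3,0)$ in $C^2(\mathcal A)$. By Lemma~\ref{lem-glue}, we can replace a small
disc around the branch point by a scaled piece of $X$, at a cost tending to zero.
Enneper's surface leaves the topology unchanged. Meeks' strip adds a cross-cap,
which splits off orthogonally in $H_1$ and contributes $\pm1$ to $\eta$.

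\begin{theorem}\label{thm-twelve}
Every regular homotopy class of closed surfaces in $\R^3$ has $\beta\le12\pi$.
Equality holds whenever $\eta$ is odd. If $\eta=\pm2$, then
$\beta\le W(\tau_{1,2})<10\pi$.
\end{theorem}

\begin{proof}
For $\eta=0$ use Theorem~\ref{thm-even} or, in the orientable case, the known
bound $\beta<8\pi$ \cite{Kusner}. For $\eta\ne0$, the list in
Section~\ref{sec-surface} shows that every class arises by attaching handles
to one of
\[
(\R P^2,\pm1),\qquad(\text{Klein bottle},\pm2),\qquad
(T^2\#\R P^2,\pm3),\qquad(T^2,4).
\]
By Corollary~\ref{cor-monotone} and reflection, it suffices to treat these, with
one choice of sign. The second is Example~\ref{exa-lawson}. For the first take
the cover $z\mapsto z^3$, and insert one Enneper surface and one Meeks strip.

For the other two take the torus $w^3=z^3-1$, with the covering map $z$. It has
three branch points. On curves avoiding them, $q$ is defined by the covering
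map, so it is invariant under the deck transformation of order three. This
transformation is a rotation of the torus, and permutes the three non-zero
classes $a$, $b$, $a+b$ cyclically. Hence
\[
q(a)=q(a+b)=2q(a)+2 .
\]
So $q=2$ on all three classes. Inserting three Enneper surfaces gives a torus
with $\eta=4$. Inserting two of them and one Meeks strip gives $T^2\#\R P^2$
with $\eta=4\pm1$. In each case the energy is less than $12\pi+\ep$.

The equality for odd $\eta$ follows from \eqref{eq-odd}.
\end{proof}

\subsection{Existence}\label{subsec-existence}

The surfaces in Theorem~\ref{thm-even} degenerate along curves with $q=0$.
We shall see that below $12\pi$ this is the only kind of degeneration. It
preserves the invariant $\eta$, so a non-zero invariant survives in the limit.

We recall the standard description of a sequence of conformal structures on
$\Sg$ when $\chi(\Sg)\le0$. It comes from Mumford's compactness theorem and the
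collar lemma \cite{Hummel}, applied on the orientation cover, and for $\chi=0$
from the list of flat metrics. Pass to a subsequence and pull back by
diffeomorphisms. Then there are metrics $h_k$ in the given conformal classes, and
$r\ge0$ disjoint two-sided simple closed curves $c_j$, none bounding a disc,
such that:
\begin{itemize}
\item each $c_j$ lies in a flat cylinder $Z_j$ of circumference $2\pi$, whose
length tends to infinity;
\item the components $P_1,\dots,P_s$ of the complement of these disjoint
cylinders converge smoothly, together with their neighbourhoods of any fixed
width.
\end{itemize}
A piece may be an annulus or a M\"obius band; the latter accounts for a short
one-sided geodesic. The integrals $\int|K_{h_k}|$ are bounded. Let $\Sg_i$ be
$P_i$ with its boundary circles closed by discs. No component of
$\Sg\setminus P_i$ is a disc, so $\chi(\Sg_i)\ge\chi(\Sg)$.

Weak immersions, and their invariants $q$ and $\eta$, are explained in the
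Appendix.

\begin{proposition}\label{prop-compact}
Suppose $\chi(\Sg)\le0$ and $\beta=\beta(\Sg,\eta)<12\pi$. Then there are
surfaces $\Sg_i$ as above and conformal weak immersions $F_i:\Sg_i\to\R^3$ with
\[
W(F_i)\le\beta\quad\text{for each $i$},\qquad \sum_i\eta(F_i)=\eta .
\]
\end{proposition}

\begin{proof}
Take a minimizing sequence $f_k$ and decompose its conformal structures as above.
We may assume that $q$ does not depend on $k$. Write the induced metrics as
$e^{2u_k}h_k$, and let $\bar u_k(p)$ be the mean of $u_k$ over the $h_k$-ball of
radius one about $p$.

First we show that $q(c_j)=0$ for all $j$. The choice of base point below adapts
the argument for degenerating tori in \cite{KL}. Call $Z_j$ \emph{twisted} if
$q(c_j)=2$, and suppose that such a cylinder exists. The boundary of a piece
$P_i$ is null-homologous, and $q$ is additive on disjoint curves. Hence an even
number of the boundary circles of $P_i$ belong to twisted cylinders.

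Let $G$ be the union of the twisted cylinders and the pieces adjacent to them.
Choose $p_k\in G$ minimizing $\bar u_k$ on $G$, and apply
Lemma~\ref{lem-limit} with these base points. Along a subsequence, either $p_k$
stays at bounded distance from a piece contained in $G$, or it goes deep into a
twisted cylinder. In both cases the limit surface has at least two ends coming
from twisted cylinders.

On these ends $\bar u_k\ge\bar u_k(p_k)$. By part (iii) of the lemma, the limit
map sends both punctures to the same point. By part (ii) each has even
multiplicity. Then \eqref{eq-LYweak} gives $\beta\ge16\pi$, a contradiction.

Now apply Lemma~\ref{lem-limit} with base points in $P_i$. We obtain a possibly
branched conformal map $F_i$ of $\Sg_i$ with $W(F_i)\le\beta$. A small loop about
an exceptional point either bounds a disc in $\Sg$ or is parallel to some $c_j$.
So $q=0$ on it, and the multiplicity is odd. It is less than three by
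\eqref{eq-LYweak}, hence equal to one. Thus $F_i$ is a weak immersion.
By part (i) its quadratic form is the one induced by $q$. Lemma~\ref{lem-cut}
gives $\sum\eta(F_i)=\eta$.
\end{proof}

\begin{theorem}\label{thm-exist}
The regular homotopy class of Lawson's Klein bottle contains a smooth minimizer
of $W$. More generally, let $\Sg$ be non-orientable of even genus $h$, and let
$\eta=\pm2$. Then $\beta(\Sg,\eta)$ is the energy of a smooth Willmore surface
of even genus $h'\le h$ and invariant $\eta$, which is minimizing in its own
class.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm-twelve} we may apply Proposition~\ref{prop-compact}.
Lemma~\ref{lem-weak} gives
\[
\beta(\Sg_i,\eta(F_i))\le W(F_i)<12\pi ,
\]
so every $\eta(F_i)$ is even by \eqref{eq-odd}. Their sum is $\pm2$, hence one of
them is $\pm2$. After a reflection we may assume $\eta(F_i)=\eta$.

This $\Sg_i$ is non-orientable, of even genus $h'$ with $2\le h'\le h$. By
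Corollary~\ref{cor-monotone},
\[
\beta(\Sg,\eta)\le\beta(\Sg_i,\eta)\le W(F_i)\le\beta(\Sg,\eta).
\]
So equality holds throughout, and $F_i$ is smooth by Lemma~\ref{lem-weak}.
For the Klein bottle, $h'=h=2$.
\end{proof}

\subsection{Characterization of the classes with infimum $8\pi$}
\label{subsec-char}

Putting these results together, we can place every class with respect to the
Li--Yau threshold.

\begin{theorem}\label{thm-char}
Consider the regular homotopy class $(\Sg,\eta)$ of a closed surface in $\R^3$.
\begin{enumerate}
\item[(i)] $\beta<8\pi$ if and only if $\Sg$ is orientable and $\eta=0$.
\item[(ii)] $\beta=8\pi$ if and only if $\Sg$ is non-orientable and $\eta=0$.
In this case the infimum is not attained.
\item[(iii)] $8\pi<\beta\le12\pi$ if and only if $\eta\ne0$.
\end{enumerate}
\end{theorem}

\begin{proof}
The three conditions on $(\Sg,\eta)$ cover all cases, so it suffices to prove
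the ``if'' parts. The first is known \cite{Kusner}, and the second is
Theorem~\ref{thm-even}. In the third, the upper bound is
Theorem~\ref{thm-twelve}.

Suppose that $\eta\ne0$ and $\beta\le8\pi$. Then $\chi(\Sg)\le0$, since the
sphere has $\eta=0$ and the projective plane is excluded by \eqref{eq-odd}.
Proposition~\ref{prop-compact} gives a weak immersion $F_i$ with $\eta(F_i)\ne0$
and $W(F_i)\le8\pi$. Its class contains no embedding, so its infimum is at
least $8\pi$. By Lemma~\ref{lem-weak}, $F_i$ is a smooth minimizer with
$W(F_i)=8\pi$. This contradicts Lemma~\ref{lem-strict}.
\end{proof}

\begin{remark}
There are three classes of Klein bottles, with $\eta=0,2,-2$. The smallest
infimum belongs to the first, which has no minimizer. The other two are mirror
images and do have minimizers. So the conjecture on $\tau_{1,2}$ should be
restricted to its own regular homotopy class. In that form it remains open.
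The corresponding problem in $\R^4$, where the infimum is below $8\pi$
\cite{BHM}, is not affected by our examples.
\end{remark}

\renewcommand{\thetheorem}{A-\arabic{theorem}}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{theorem}{0}
\setcounter{equation}{0}
\section*{Appendix}

A \emph{weak immersion} is a map in $W^{2,2}\cap W^{1,\infty}$ whose induced
metric is bounded below, almost everywhere, by a smooth metric. On an open
surface these conditions are understood locally. For a conformal weak immersion
of a disc we write the metric as $e^{2u}|\dd z|^2$, and $A$ denotes the second
fundamental form. We use three known results.

\begin{itemize}
\item[(H)] \cite[Section~5.1]{Helein}, \cite{MS}, \cite[Section~2]{KL}.
There is $\ep_0>0$ with the following property. Let $f_k$ be conformal immersions
of a disc with $\int|A_k|^2\dd A\le\ep_0$ and with $u_k$ bounded in $L^1$. Then
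$u_k$ is locally uniformly bounded, and $\dd f_k$ is locally bounded in $W^{1,2}$.

\item[(KL)] \cite[Section~3]{KL}. A conformal weak immersion of a punctured disc,
with finite area and $\int|A|^2\dd A<\infty$, extends in $W^{2,2}$ over the
puncture. Moreover $u=(m-1)\log|z|+\omega$, where the \emph{multiplicity} $m$ is
a positive integer and $\omega\in C^0\cap W^{1,2}$. If $F$ is a conformal weak
immersion of a closed surface, apart from finitely many such points, then
\begin{equation}\label{eq-LYweak}
W(F)\ge4\pi\sum_{F(p)=P}m(p)\qquad\text{for every $P\in\R^3$.}
\end{equation}
For a non-orientable surface, apply this to the orientation cover.

\item[(R)] \cite{Riviere,Riviere2}. A conformal weak immersion which is critical
for $W$ under all variations $F+t\phi$, with $\phi$ smooth, is a smooth Willmore
immersion.
\end{itemize}

\begin{lemma}\label{lem-weak}
A weak immersion $F$ of a closed surface $\Sg$ has well defined invariants $q$ and
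$\eta$, and $W(F)\ge\beta(\Sg,\eta(F))$. If $F$ is conformal and equality holds,
then $F$ is smooth.
\end{lemma}

\begin{proof}
Let $F_\delta$ be the mollifications of $F$, formed with a partition of unity.
By the Poincar\'e inequality, the mean oscillation of $\dd F$ on discs of radius
$\delta$ tends to zero uniformly. So every value of $\dd F_\delta$ is close to a
value of $\dd F$ at a nearby point. For small $\delta$ the $F_\delta$ are
therefore immersions, with uniformly bounded and non-degenerate differentials.

They depend continuously on $\delta$, so they have the same $q$, which we assign
to $F$. Since $F_\delta\to F$ in $W^{2,2}$, we have $W(F_\delta)\to W(F)$. This
proves the inequality. For small $t$ the map $F+t\phi$ is a weak immersion with
the same $q$. In the case of equality $F$ is thus critical, and (R) applies.
\end{proof}

The value $q(c)$ is stable under weak convergence, by the usual slicing argument
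(compare \cite{White}). Indeed, on almost every curve of a smooth family of
perturbations of $c$, the differential $\dd F$ is continuous, and is the uniform
limit of a sequence of the $\dd F_\delta$. So $q(c)$ can be read off on such a
curve.

Suppose now that $f_k\rightharpoonup F$ in $W^{2,2}$ near $c$, with uniformly
bounded and non-degenerate differentials. By Fatou's lemma, a subsequence of
$\dd f_k$ is bounded in $W^{1,2}$ on one such curve, and so converges uniformly
there. Hence $q_{f_k}(c)=q_F(c)$ along that subsequence.

The last lemma follows the compactness theory of \cite{KL}, keeping track of $q$.
We use the notation of Subsection~\ref{subsec-existence}.

\begin{lemma}\label{lem-limit}
Let $f_k$ be the minimizing sequence and let $p_k\in\Sg$. Along a subsequence,
$(\Sg,h_k,p_k)$ converges to a closed surface $\Sg'$ with punctures at its
cylindrical ends. Here $\Sg'$ is some $\Sg_i$, or a sphere with two punctures
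arising from one cylinder.

There are a finite set $S\subset\Sg'$ containing the punctures, and a map
$F:\Sg'\to\R^3$ which is a conformal weak immersion outside $S$ and is as in
{\rm (KL)} at $S$. It satisfies $W(F)\le\beta$, and:
\begin{enumerate}
\item[(i)] $q_F=q$ on curves in $\Sg'\setminus S$;
\item[(ii)] the multiplicity at a point of $S$ is odd if and only if $q=0$ on a
small loop around it;
\item[(iii)] all punctures on whose ends $\bar u_k\ge\bar u_k(p_k)$ have the same
image under $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
The convergence of the domains follows from their decomposition. Scale $f_k$ so
that $\bar u_k(p_k)=0$. By the Gauss equation,
$\int|A_k|^2\dd A=4W(f_k)-4\pi\chi(\Sg)$ is bounded. Hence
$\|\Delta_{h_k}u_k\|_{L^1(\Sg)}\le M$ for a constant $M$.

We first bound $u_k$. Let $\Omega$ be a smooth compact connected domain of the
limit, containing the unit ball at the base point. Let $v$ be $u_k$ minus its
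median on $\Omega$, and let $v_\lambda$ be $v$ truncated at $\pm\lambda$.
Integration by parts over $\Sg$ gives $\int|\nabla v_\lambda|^2\le\lambda M$.
By the Sobolev--Poincar\'e inequality,
$\|v_\lambda\|_{L^4(\Omega)}^4\le C\lambda^2M^2$. Therefore
\[
\big|\Omega\cap\{|v|\ge\lambda\}\big|\le CM^2\lambda^{-2}.
\]
So $v$ is bounded in $L^1(\Omega)$, and by our normalization so is $u_k$.
As its Laplacian is bounded in $L^1$ too, a subsequence converges in
$L^1_{\rm loc}$.

We may assume that the measures $|A_k|^2\dd A$ converge. Let $S$ consist of the
punctures and of the points of mass at least $\ep_0$. Apply (H) in converging
isothermal charts. After translations, $f_k$ converges weakly in
$W^{2,2}_{\rm loc}(\Sg'\setminus S)$ to a conformal weak immersion $f$. Its metric
is $e^{2u}h$, where $u=\lim u_k$ and $h=\lim h_k$.

Next we find a ball which is missed by a subsequence. The monotonicity formula
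\cite{Simon} bounds the area of $f_k$ in the unit cube. It also gives
\[
1\le C\big(\rho^{-2}{\rm Area}(B)+W(B)\big)
\]
for a ball $B$ of radius $\rho$ whose concentric half meets the surface. Place
$N^3$ disjoint balls of radius $1/(2N)$ in the cube. If all their halves met the
surface, we would get $N^3\le C'(N^2+1)$. So for a large fixed $N$ one of them is
missed, and along a subsequence it is always the same.

Let $\iota$ be an orientation preserving M\"obius transformation with its pole at
the centre of this ball. The surfaces $\iota\circ f_k$ lie in a fixed ball and have
the same energy and the same $q$ as $f_k$. Their areas are bounded, since
${\rm Area}=-\int\<\vec H,f\>\,\dd A$ for every closed immersed surface $f$. Thus
$F=\iota\circ f$ has finite area and finite total curvature, and (KL) applies.
Lower semicontinuity gives $W(F)\le\beta$. The stability of $q$ gives (i).

For (ii), take a coordinate centred at a point of $S$ with multiplicity $m$.
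By (KL), the maps $\delta^{-m}(F(\delta z)-F(0))$ subconverge weakly in
$W^{2,2}_{\rm loc}(\C^*)$ as $\delta\to0$. The limit has $A=0$ and conformal factor
a constant times $|z|^{m-1}$. Up to a similarity it is $(z^m,0)$. Its frame turns
$m$ times along the unit circle, so $q=0$ exactly when $m$ is odd.

For (iii), suppose that $F$ does not send such a puncture to $\iota(\infty)$.
Then $\iota^{-1}$ is smooth near its image. In the coordinate $z=e^{-t+ix}$ of the
cylindrical end, (KL) gives $u=-mt+O(1)$ as $t\to\infty$. But the means of $u$ over
unit balls in this end are non-negative, a contradiction.
\end{proof}

\end{document}
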